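\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\slth}{\widehat{\mathfrak{sl}}_2}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\bz}{{\mathbf 0}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetric polynomials and non-abelian statistics]
{Non-abelian statistics of Moore--Read and Read--Rezayi quasiholes
at $\nu\ge k(k+1)/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
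Symmetric polynomials which vanish when $k+1$ variables coincide are the
quantum Hall wave functions of Moore--Read and Read--Rezayi.
Moore and Read conjectured that the adiabatic transport of their quasiholes
is the monodromy of conformal blocks.
We prove this for every $k\ge2$, every even number of quasiholes and every real
filling factor $\nu\ge k(k+1)/2$.
The conformal blocks are orthonormal up to an error which is exponentially
small in the distance between the quasiholes, uniformly in the number of particles.
Hence the Berry holonomy converges to the Jones representation, up to explicit phases.
In this range of $\nu$ the underlying particles are abelian anyons.
The bosonic and fermionic filling factors are not covered.
\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $k\ge2$, and let $F^{(k)}_N$ denote the space of symmetric
polynomials $P(x_1,\dots,x_N)$ such that
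\begin{equation}\label{wheel}
P=0\quad\text{whenever $k+1$ of the variables coincide.}
\end{equation}
By \cite{FS}, these are the correlation functions of the current $e(x)$ of
$\slth$ at level $k$. Feigin, Jimbo, Miwa and Mukhin \cite{FJMM} found a basis of
$F^{(k)}_N$ made of Jack polynomials.
After multiplication by $\prod_{i<i'}(x_i-x_{i'})^M$, the same polynomials become the
wave functions of Moore and Read \cite{MR} (for $k=2$) and of Read and Rezayi \cite{RR},
at the filling factor $\nu=k/(Mk+2)$.
These wave functions were proposed because their excitations should obey non-abelian
statistics. Whether they do is a question about the scalar product on $F^{(k)}_N$.

To formulate it, let $n\ge2$ be even, let $D$ be a large integer, and put
\[
N=kD-\frac n2,\qquad \alpha=-M=\frac2k-\frac1\nu,\qquad \Phi=2D-\alpha(N-1).
\]
For polynomials of degree at most $2D-2$ in each variable, set
\begin{equation}\label{sp}
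(P,P')=\int_{\C^N}\overline{P}P'\prod_{i<i'}|x_i-x_{i'}|^{-2\alpha}
\prod_i\Bigl(1+\frac{|x_i|^2}N\Bigr)^{-\Phi}d^2x_i .
\end{equation}
This describes $N$ particles in a uniform magnetic field on the sphere with metric
$|dx|/(1+|x|^2/N)$. All distances below refer to this metric.
The states with quasiholes at $w_1,\dots,w_n$ are the polynomials
$P\in F^{(k)}_N$ of the above degree such that
\begin{equation}\label{hole}
P=0\quad\text{if}\quad x_1=\dots=x_k=w_a\qquad(1\le a\le n).
\end{equation}
They are the correlation functions $P_s$ of the conformal blocks $s$ with spin $1/2$ at
each $w_a$.

The bundle of these states has two connections. One is the Knizhnik--Zamolodchikov (KZ)
connection, whose monodromy is the Jones representation of the braid group.
The other is the Berry connection of \eqref{sp}, which governs adiabatic motion.
The conjecture of Moore and Read, often called ``holonomy equals monodromy'', says that for
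distant quasiholes they agree up to explicit scalars. For KZ-horizontal $s$, set
\begin{gather}
\Psi_s=P_s\prod_{a<b}(w_a-w_b)^{\gamma}\prod_a\Bigl(1+\frac{|w_a|^2}N\Bigr)^{-\rho/2},
\label{Psi}\\
\gamma=\frac{\nu}{k^2}-\frac1{2k},\qquad \rho=D-\frac{3}{2(k+2)}+(n-1)\gamma .\notag
\end{gather}
Let $(s,s')_{KZ}$ be the monodromy invariant scalar product.
In the form used in \cite{NW,Re,BGN}, the conjecture reads
\begin{equation}\label{conj}
(\Psi_s,\Psi_{s'})=Z_N\bigl((s,s')_{KZ}+O(e^{-cr})\bigr),
\end{equation}
where $r$ is the least distance between the quasiholes and $Z_N$ does not depend on
their positions.

Read \cite{Re} derived \eqref{conj} from a screening hypothesis.
For $k=2$, Bonderson, Gurarie and Nayak \cite{BGN} reduced it to screening in a
two-component plasma. There is also numerical evidence, see \cite{WERB}.
To our knowledge, \eqref{conj} has not been proved for any $\nu$ in any non-abelian case.
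Rigorous results exist for the abelian case $k=1$. They include the statistics of holes at
$\nu=1$ \cite{LLR} and the recent spectral gap at $\nu=1/3$ \cite{OAI,Gao}.
In another direction, Ramadas \cite{Ra} (see also \cite{Bel}) expressed $(s,s')_{KZ}$
exactly by an integral over $n/2$ variables, with exponent $\alpha=2/(k+2)$ and with no
magnetic field. The idea of relating \eqref{wheel} to the convergence of an integral goes back
to that work.

In this paper we prove \eqref{conj}, uniformly in $N$, for all $k\ge2$ and all real
\begin{equation}\label{range}
\nu\ge\frac{k(k+1)}2,\qquad\text{that is,}\qquad \frac2{k+1}\le\alpha<\frac2k
\end{equation}
(Theorem \ref{thm:main}). We deduce that the Berry holonomy is the monodromy of
\eqref{Psi} times the Aharonov--Bohm phase, up to an exponentially small error
(Corollary \ref{cor:berry}).
In the plasma analogy, \eqref{range} is a high temperature range. The particles $x_i$ are
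then abelian anyons, as in \cite{GWW}. The values $M=0,1,2,\dots$, which describe bosons and
electrons, lie outside \eqref{range}, and for them the conjecture remains open.

The proof has three ingredients.
First, in the range \eqref{range} the condition \eqref{wheel} is equivalent to square
integrability. This makes the $L^2$ theory of $\dbar$ available, and gives exponential
decay of correlations.
Second, the KZ derivative in $w_b$ can be read off from a system with $k$ more particles,
by looking only near $w_b$. The Ohsawa--Takegoshi theorem shows that the two systems have
comparable norms.
Third, it follows that a local observable almost commutes with the braiding of distant
quasiholes. Since the Jones representation is irreducible, the observable is almost a scalar.

Section \ref{sec:2} contains the algebraic preparation and the criterion for square
integrability. In Section \ref{sec:3} we establish the analytic estimates.
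Theorem \ref{thm:main} is stated and proved in Section \ref{sec:4}.
In Section \ref{sec:5} we comment on the cases $k=2,3$ and on the range of $\nu$.

\section{Correlation functions and zero conditions}\label{sec:2}

From now on $k,n,\nu$ are fixed and \eqref{range} holds.

\subsection{Correlation functions}
We first recall what we need about conformal blocks.
Let $\mathcal L_0,\mathcal L_1$ be the irreducible level $k$ modules of $\slth$ with top
components $\C$ and $\C^2$. Let $V=V(w)$ be the space of conformal blocks on $\PP^1$
with $\mathcal L_1$ at distinct points $w_1,\dots,w_n\in\C$ and $\mathcal L_0$ at $\infty$.
The following facts are known.
\begin{enumerate}
\item[(i)] Restriction to the top components identifies $V$ with the space of
$\mathfrak{sl}_2$-invariant linear forms $s$ on $(\C^2)^{\otimes n}$ such that
$s\circ(\sum_aw_ae^{(a)})^{k+1}=0$ \cite{FSV,Bea}.
\item[(ii)] The spaces $V(w)$ form a bundle with the flat KZ connection. For a horizontal
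section, $\partial/\partial w_b$ acts on correlation functions as the Sugawara operator
$L_{-1}$ at $w_b$ \cite{TK}.
\item[(iii)] The monodromy representation of the braid group $B_n$ is unitary.
Up to a character, it is the Jones representation at $q=e^{2\pi i/(k+2)}$ for the diagram
$(n/2,n/2)$. Its restriction to $B_{n-1}$, which corresponds to $(n/2,n/2-1)$, is
irreducible \cite{TK,We}.
\end{enumerate}
We fix a horizontal, braid invariant scalar product $(s,s')_{KZ}$.

Let $v_0\in\mathcal L_1$ be the highest weight vector and let $v_1=f_0v_0$. Let $v_2$ be the
multiple of $f_{-1}^{k-1}v_1$ with $e_1^{k-1}v_2=v_1$. Put
\[
(p_0,p_1,p_2)=(0,1,k),\qquad (l_0,l_1,l_2)=(1,k-1,1).
\]
Then $2p_j+l_j=1+kj$, the vector $v_j$ has $h_0$-weight $1-2p_j$, and
\begin{equation}\label{vj}
e_mv_j=0\quad(m\ge j),\qquad e_{j-1}^{k-l_j+1}v_j=0,\qquad e_j^{l_j}v_{j+1}=v_j .
\end{equation}
Let $\xi_D\in\mathcal L_0$ be the extremal vector of $h_0$-weight $-2kD$. It satisfies
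$e_m\xi_D=0$ for $m\ge2D$ and $L_{-1}\xi_D=-Dh_{-1}\xi_D$, and we normalize it by
$e_{2D-1}^k\xi_D=\xi_{D-1}$. All these vectors are killed by $h_m$ and $L_m$ for $m>0$.

For $\bj=(j_1,\dots,j_n)\in\{0,1,2\}^n$ and $s\in V$, set $N_\bj=N+\sum_ap_{j_a}$ and
\[
P^\bj_s=\bigl\langle \xi_D(\infty)\,e(x_1)\cdots e(x_{N_\bj})\,
v_{j_1}(w_1)\cdots v_{j_n}(w_n)\bigr\rangle_s .
\]
The polynomial $P_s$ of the Introduction is $P^\bz_s$.

For horizontal $s$, the function $P^\bj_s$ is covariant under M\"obius transformations.
Indeed, $L_{-1}$ at $\infty$ acts as multiplication by
$D(2\sum x_i+\sum(1-2p_{j_a})w_a)$, so its only effect in the Ward identities is to shift
the conformal weights. For $P_s$ the resulting weights are
\begin{equation}\label{weights}
1-D\ \text{ in }x_i,\qquad \frac3{4(k+2)}-\frac D2\ \text{ in }w_a .
\end{equation}
By covariance we may also allow $w_a=\infty$. In the formulas below $1/w_a$ is then $0$.

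The next lemma expresses the KZ derivative through a function of $k$ more variables.
Suppose that $w_b=0$ and $j_b=0$, and let $\bj''$ be obtained from $\bj$ by putting $j_b=2$.
For $y=(y_1,\dots,y_k)$ near $0$, define
\begin{equation}\label{Q}
Q_s(y;x)=P^{\bj''}_s(y,x)\prod_{m=1}^k\Bigl(y_m^2
\prod_{a\ne b}\bigl(1-\tfrac{y_m}{w_a}\bigr)^{\alpha p_{j_a}}
\prod_{i=1}^{N_\bj}\bigl(1-\tfrac{y_m}{x_i}\bigr)^{-\alpha}\Bigr).
\end{equation}

\begin{lem}\label{lem:KZ}
The Taylor expansion of $Q_s$ has the form
\[
Q_s=P^\bj_s\sum_my_m+A_s\sum_my_m^2+A'_s\sum_{m<m'}y_my_{m'}+O(|y|^3).
\]
There are constants $c_1,c_2$, depending only on $k$ and $\nu$, such that for horizontal $s$
\[
\partial_{w_b}P^\bj_s=c_1A_s+c_2A_s'+\lambda P^\bj_s .
\]
Here $\lambda$ is independent of $s$ and $x$. If $\bj=\bz$, then
$\lambda=\gamma\sum_{a\ne b}1/w_a$.
\end{lem}
\begin{proof}
We have $e_1^{k-2}v_2=f_{-1}v_1/(k-1)$ and $e_0^2f_{-1}v_1=2(h_{-1}v_0-e_{-1}v_1)$.
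Hence, up to terms of degree at least three,
\[
\prod_m y_m^2e(y_m)\,v_2=\sum_m y_m\,v_0+\sum_m y_m^2\,e_{-1}v_1
+\frac2{k-1}\sum_{m<m'}y_my_{m'}\,(h_{-1}v_0-e_{-1}v_1).
\]
Write $P=P^\bj_s$, $J=\sum_i1/x_i$ and $S=-\sum_{a\ne b}(1-2p_{j_a})/w_a$.
The correlation function with $h_{-1}v_0$ at $w_b$ is $(S-2J)P$. Let $E$ be the one with
$e_{-1}v_1$ at $w_b$. The factors of \eqref{Q} containing $w_a$ change $A_s$ and $A'_s$ only by
scalar multiples of $P$, and they are absent if $\bj=\bz$. Omitting them, we find
\[
A_s=E+\alpha JP,\qquad A_s+\frac{k-1}2A'_s=\Bigl(S-\frac k\nu J\Bigr)P .
\]
The Sugawara formula $(k+2)L_{-1}v_0=e_{-1}v_1+\frac12h_{-1}v_0$ gives
\[
(k+2)\partial_{w_b}P=A_s-(1+\alpha)JP+\tfrac12SP .
\]
Now eliminate $JP$. The coefficient of $SP$ in $\partial_{w_b}P$ becomes
$\frac1{k+2}\bigl(\frac12-\frac{(1+\alpha)\nu}k\bigr)=-\gamma$.
\end{proof}

\subsection{Zero conditions}
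We say that a symmetric polynomial has {\it type $l$} at $w$ if it vanishes when $k-l+1$
variables equal $w$. Equivalently, each of its monomials in the $x_i-w$ has at most $k-l$
zero exponents. Elements of $F^{(k)}_N$ have type $0$ at every point.

Let $\cF^\bj$ be the space of symmetric rational functions $P$ of $N_\bj$ variables, of
order $O(x_i^{2D-2})$ at infinity, such that
\[
\widehat P=P\prod_{i,a}(x_i-w_a)^{j_a}
\]
belongs to $F^{(k)}_{N_\bj}$ and has type $l_{j_a}$ at each $w_a$. By \eqref{vj} and the
relation $e(x)^{k+1}=0$, we have $P^\bj_s\in\cF^\bj$.
The following lemma is the first step of the filtration argument of \cite{FS}.

\begin{lem}\label{lem:full}
Let $P\in F^{(k)}_{N'}$ be non-zero and of degree at most $D'$ in each variable. Suppose that it
has types $t_1,\dots,t_q$ at $q\le D'+2$ distinct points. Then $2N'+\sum_at_a\le k(D'+2)$.
\end{lem}
\begin{proof}
Let $m\le k$ be maximal such that $P(y,\dots,y,x_{m+1},\dots,x_{N'})\ne0$.
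A symmetric polynomial which vanishes on a diagonal vanishes there to second order.
So this polynomial in $y$ has a double zero at each $x_i$. At the $a$-th point it has a zero of
order at least $m-k+t_a$. Its degree is at most $mD'$. Therefore
\[
2N'+\sum_at_a\le m(D'+2)+q(k-m)\le k(D'+2).\qedhere
\]
\end{proof}

For the data defining $\cF^\bj$ this inequality is an equality. Hence, for $D\ge n$, an
element of $\cF^\bj$ which has a higher type at some point is zero.

\begin{lem}\label{lem:res}
Let $P\in F^{(k)}_{N'}$ have type $k-l$ at $w$, where $1\le l\le k$. Then
$P(w,\dots,w,x_{l+1},\dots,x_{N'})/\prod_{i>l}(x_i-w)$ is a polynomial of type $l$ at $w$.
\end{lem}
\begin{proof}
The divisibility is the definition of type $k-l$. Expand $P$ in
$x_1-w,\dots,x_{k+1}-w$. The component of degree $k+1-l$ is a multiple of the elementary
symmetric polynomial. By \eqref{wheel} it vanishes, which is the assertion.
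\end{proof}

Let $j_b\le1$ and $l=l_{j_b}$, and let $\bj'$ be obtained from $\bj$ by raising $j_b$ by one.
By the two lemmas,
\begin{equation}\label{res}
(\res P)(x)=\Bigl[P(y_1,\dots,y_l,x)\prod_{m=1}^l(y_m-w_b)^{j_b+1}\Bigr]_{y_1=\dots=y_l=w_b}
\end{equation}
defines an injective map $\cF^{\bj'}\to\cF^\bj$. By \eqref{vj} it sends $P^{\bj'}_s$ to
$P^\bj_s$.

\begin{lem}\label{lem:iso}
For $\bj=(1,\dots,1)$, the map $s\mapsto P^\bj_s$ is an isomorphism $V\to\cF^\bj$.
\end{lem}
\begin{proof}
The statement makes sense for all $D\ge0$, and we use induction on $D$.
Let $D=0$. By partial fractions, every $P\in\cF^\bj$ can be written as
\[
P=s\Bigl(\prod_{i=1}^{n/2}\Bigl(\sum_a\frac{e^{(a)}}{x_i-w_a}\Bigr)v_1^{\otimes n}\Bigr)
\]
with a unique linear form $s$ of weight zero. The decay at infinity says that $s$ is
invariant. Then \eqref{wheel} at infinity gives the relation in (i), so that $s\in V$.

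For $D\ge1$, take the coefficient of $(x_1\cdots x_k)^{2D-2}$ at infinity.
Lemma \ref{lem:res}, applied at $\infty$ with $l=k$, shows that this maps the space for $D$
to the space for $D-1$. The map is injective by Lemma \ref{lem:full}, because $n+1\le 2D+n$.
Up to sign, it sends the correlation function of $s$ for $D$ to that for $D-1$.
\end{proof}

\subsection{Square integrability}
Here the assumption \eqref{range} enters.

\begin{prop}\label{prop:L2}
Let $P$ be a symmetric polynomial and let $1\le t_a\le k-1$. The function
\[
|P|^2\prod_{i<i'}|x_i-x_{i'}|^{-2\alpha}\prod_{i,a}|x_i-w_a|^{-\alpha(t_a+1)}
\]
is locally integrable if and only if $P$ satisfies \eqref{wheel} and has type $t_a$ at each
$w_a$. If $P$ satisfies \eqref{wheel} and has type $l$ at $w$, then its order of vanishing
along $x_1=\dots=x_m=w$ satisfies
\begin{equation}\label{ord}
\ord P+m\ge m(m+l)/k .
\end{equation}
\end{prop}
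\begin{proof}
We begin with \eqref{ord}. A non-zero homogeneous component of $P$ in
$x_1-w,\dots,x_m-w$ lies in $F^{(k)}_m$. By \cite[Theorem 4.2]{FJMM}, this space has a basis of
Jack polynomials labelled by the partitions with $\lambda_i-\lambda_{i+k}\ge2$. So the
lexicographically highest monomial of the component is labelled by such a partition.
It has at most $k-l$ zero parts. Its parts, in increasing order, are thus bounded below by the
sequence $0^{k-l}1^l2^{k-l}3^l\cdots$. For this sequence, $|\lambda|+m$ is the piecewise linear
function of $m$ which interpolates $m(m+l)/k$ at the points $m\equiv0,-l \bmod k$.
Convexity gives \eqref{ord}.

The singularities are resolved by blowing up the subspaces $x_1=\dots=x_m$, the subspaces
$x_1=\dots=x_m=w_a$, and their images under permutations \cite{DP}. Along these two kinds of
subspaces, local integrability means, respectively,
\begin{equation}\label{crit}
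\ord P+m-1>\frac\alpha2m(m-1),\qquad \ord P+m>\frac\alpha2m(m+t_a).
\end{equation}
Since $\alpha\ge2/(k+1)$, these force $\ord P>0$ for $m=k+1$ and for $m=k-t_a+1$, respectively.
Conversely, assume the zero conditions. By \eqref{ord}, the left hand sides in \eqref{crit} are at
least $m(m-1)/k$ and $m(m+t_a)/k$. (For the first one, use $l=0$ if $m\ge k$, and $\ord P\ge0$ if
$m\le k$.) Since $\alpha<2/k$, both inequalities hold.
\end{proof}

\section{The measures $\mu_\bj$ and their properties}\label{sec:3}

In the rest of the paper, $c$ and $C$ denote positive constants which depend only on $k,\nu,n$.
They may change from line to line. We assume that $N$ is large.

\subsection{The measures $\mu_\bj$}
We pin the quasiholes by auxiliary singularities in the measure. They will be removed at the end of
the proof. Let
\[
[x,y]=\frac{|x-y|}{\sqrt{(1+|x|^2/N)(1+|y|^2/N)}}
\]
be the chordal distance. Fix a smooth function $\vartheta\le0$ on $(0,\infty)$ which equals
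$\log t$ for $t\le1/2$ and $0$ for $t\ge1$. For a constant $R$, set
$\theta_a(x)=\vartheta([x,w_a]^2/R^2)$.
{\it We always assume that the distances between the $w_a$ are at least $10R$.}
With $\eta=k/(2\nu)=1-k\alpha/2$, define
\begin{gather*}
W_\bj(x)=\Bigl(1+\frac{|x|^2}N\Bigr)^{-\Phi}\prod_a|x-w_a|^{2\alpha p_{j_a}}
e^{(j_a\eta-\alpha)\theta_a(x)},\\
d\mu_\bj=\frac1{N_\bj!}\prod_{i<i'}|x_i-x_{i'}|^{-2\alpha}\prod_{i=1}^{N_\bj}W_\bj(x_i)\,d^2x_i .
\end{gather*}
The expression $|P|^2d\mu_\bj$ is covariant under rotations of the sphere, up to a constant factor.
Near $w_a$, the function $W_\bj(x)|x-w_a|^{-2j_a}$ is $|x-w_a|^{-\alpha(l_{j_a}+1)}$ times a smooth
positive function. By Proposition \ref{prop:L2}, $\cF^\bj$ is therefore exactly the space of
symmetric functions in $L^2(\mu_\bj)$ which are holomorphic away from the singularities of the measure.

Away from the $w_a$, the magnetic field $-(1+|x|^2/N)^2\partial\dbar\log W_\bj$ equals
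$\Phi/N+O(R^{-2})$, and $\Phi/N\to1/\nu$. We fix $R$ so large that the terms $O(R^{-2})$, here and in
the proof of Proposition \ref{prop:OT}, are smaller than $1/(4\nu)$.

For a function $F$ of the $x_i$, we write
\[
\av F_\bj(s,s')=\int F\,\overline{P^\bj_s}P^\bj_{s'}\,d\mu_\bj,\qquad
\|s\|_\bj^2=\av1_\bj(s,s).
\]
To {\it center at $w_b$} means to rotate $w_b$ to $0$ and to replace $|x-w_a|$ by $|1-x/w_a|$
$(a\ne b)$ in $W_\bj$. This multiplies all the forms $\av F_\bj$ by a common constant.

\subsection{The number of particles near a quasihole}
Let $m_a$ be the number of $x_i$ with $[x_i,w_a]\le R$.

\begin{lem}\label{lem:num}
Let $0\ne P\in\cF^\bj$, and let $\EE$ denote expectation in the probability measure proportional
to $|P|^2d\mu_\bj$. For each $z>1$, we have $\EE z^{m_a}\le C_z$.
There is a constant $\delta\in(0,R/6)$ such that, with probability at least $1/2$, no $x_i$ satisfies
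$[x_i,w_a]\le3\delta$.
\end{lem}
\begin{proof}
Center at $w_a$, put $l=l_{j_a}$, and let $m(t)$ be the number of $x_i$ with $|x_i|<t$, for $t\le4R$.
Condition on $m(t)=m$ and on the points outside this disc. The density of the $m$ inner points has the form
\[
|g(x_1,\dots,x_m)|^2\prod_{i<i'}|x_i-x_{i'}|^{-2\alpha}
\prod_i|x_i|^{-\alpha(l+1)}e^{-\varphi(|x_i|^2)} .
\]
Here $|\varphi'|\le C$, and $g$ is holomorphic, with order at the origin bounded below by \eqref{ord}.
The homogeneous components of $g$ are orthogonal on each polydisc. Rescaling them, we obtain for $t'<t$
\[
\mathrm{Prob}\bigl(m(t')=m\mid m(t)=m\bigr)\le(t'/t)^{m(m+l)/\nu}e^{Cm(t^2-t'^2)} .
\]
Let $\psi$ be increasing. The non-decreasing function $u(t)=\EE\psi(m(t))$ then satisfies, almost everywhere,
\[
tu'(t)\ge\EE\Bigl[\bigl(\psi(m)-\psi(m-1)\bigr)\,m\Bigl(\frac{m+l}\nu-Ct^2\Bigr)\Bigr],\qquad m=m(t).
\]
For $\psi(m)=z^m$, Jensen's inequality gives $tu'\ge c_zu(\log u)^2-C_z$.
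If $u(2R)$ were larger than a suitable constant, $u$ would blow up before $t=4R$.
This proves the first assertion.
For $\psi(m)=m$ we get $tu'\ge u/\nu$ for $t\le c$. Hence $u(t)\le Ct^{1/\nu}$, and the second assertion follows.
\end{proof}

\subsection{Adding particles}
We use the Ohsawa--Takegoshi theorem in the following form \cite[Theorem 4.1]{De}.
Let $X$ be a Stein manifold with Hermitian line bundles $E$ and $L$. Let $\sigma$ be a section of $E$
which vanishes transversally along $Y$, with $|\sigma|\le e^{-1}$. Assume that the curvatures satisfy
$\Theta_L-\Theta_E\ge0$ and $\Theta_L-2\Theta_E\ge0$. Then a holomorphic section $f$ of $K_X\otimes L$ on
$Y$, for which the right hand side below is finite, has a holomorphic extension $\tilde f$ with
\begin{equation}\label{OT}
\int_X\frac{|\tilde f|^2}{|\sigma|^2\log^2|\sigma|}\,dV_X\le
C_0\int_Y\frac{|f|^2}{|d\sigma|^2}\,dV_Y .
\end{equation}
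The constant $C_0$ is absolute. In particular it does not depend on $\dim X$.

\begin{prop}\label{prop:OT}
The map \eqref{res} is bijective, and $s\mapsto P^\bj_s$ is an isomorphism $V\to\cF^\bj$ for all $\bj$.
If we center at $w_b$, then $\|s\|_{\bj'}\le C\|s\|_\bj$.
\end{prop}
\begin{proof}
Let $P\in\cF^\bj$ and $l=l_{j_b}$. For a set $I$ of $l$ indices, let $Z_I\subset(\PP^1)^{N_{\bj'}}$ be given
by $x_i=0$ $(i\in I)$. Remove the pairwise intersections of the $Z_I$ and blow up the $Z_I$.
Choose an affine open subset $X$ which meets the divisor over each $Z_I$, and which avoids all the other
divisors lying over $x_i=x_{i'}$ or $x_i=w_a$. Let $Y\subset X$ be the union of the divisors over the $Z_I$.
Put $\Theta=\sum_i\theta_b(x_i)\le0$.

We let $E=\mathcal O(Y)$, with the metric $|\sigma|^2=e^{-2+\Theta/l}$ on its canonical section. We let
$K_X\otimes L$ be the pull-back of the line bundle whose sections are the polynomials $\widehat{P'}$ of the degree
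prescribed for $\bj'$. Its metric is defined by
\[
|\widehat{P'}|^2\,dV_X/|\sigma|^2=e^{-\eta\Theta}|P'|^2d\mu_{\bj'} .
\]
Denote the variables in $I$ by $y_1,\dots,y_l$. As $y\to0$, the right hand side is asymptotic to a constant,
depending only on $R,k,\nu,j_b$, times
\begin{equation}\label{asy}
\frac{N_\bj!}{N_{\bj'}!}\;|\res P'|^2d\mu_\bj\cdot
\prod_{m<m'}|y_m-y_{m'}|^{-2\alpha}\prod_m|y_m|^{\alpha(l-1)-2}d^2y_m .
\end{equation}
The measure in $y$ is scale invariant. Hence the metric is smooth and positive on $X$.
This measure is locally integrable on $\C^l\setminus\{0\}$. Indeed, the conditions analogous to \eqref{crit}
are $\alpha m<2$ for $2\le m\le l$, and $\alpha m(l-m)/2>0$ for $0<m<l$.
So it induces a finite measure on $\PP^{l-1}$.

The form $\Theta_L-\Theta_E$ is the pull-back of the sum of the magnetic fields of $W_{\bj'}e^{-\eta\theta_b}$
in the individual variables. The form $\Theta_E$ is a similar sum with fields $O(R^{-2})$.
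Thus the curvature conditions hold.

Define $f$ on $Y$ by prescribing the residue \eqref{res} along each $Z_I$ to be $P$.
There are $\binom{N_{\bj'}}l$ sets $I$. By \eqref{asy}, the right hand side of \eqref{OT} is therefore at most
$C\int|P|^2d\mu_\bj$. Since $\log^2|\sigma|\le Ce^{-\eta\Theta}$, we obtain an extension $P'$ with
\[
\int|P'|^2d\mu_{\bj'}\le C\int|P|^2d\mu_\bj .
\]
Being square integrable, $\widehat{P'}$ extends to a polynomial. The symmetrization of $P'$ lies in
$\cF^{\bj'}$, has residue $P$, and satisfies the same bound.
The proposition follows from the injectivity of $\res$ and Lemma \ref{lem:iso}.
\end{proof}

\subsection{Decay of correlations}
Let $\Pi$ be the orthogonal projection of $L^2(\mu_\bj)$ onto $\cF^\bj$. The next estimate is a
$\dbar$ version of the method of Helffer and Sj\"ostrand \cite{HS}.

\begin{prop}\label{prop:cl}
For $m=1,2$, let $u_m=F_mP_m$, where $P_m\in\cF^\bj$ and $F_m$ is a symmetric Lipschitz function.
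Suppose that $\dbar_{x_i}F_m=0$ whenever $x_i$ lies outside a closed set $\Lambda_m$. Then
\[
\bigl|(u_1,(1-\Pi)u_2)\bigr|\le Ce^{-c\dist(\Lambda_1,\Lambda_2)}\|\dbar u_1\|\,\|\dbar u_2\|,
\]
where the scalar product and the norms are taken with respect to $\mu_\bj$.
\end{prop}
\begin{proof}
After passing from $P$ to $\widehat P$, we deal with sections of a line bundle on $(\PP^1)^{N_\bj}$.
The singularities of its metric are factors $e^{-t\ell}$ with $t>0$, where $\ell=\log[x_i,x_{i'}]^2$ or
$\ell=\log[x_i,w_a]^2$. Replace each $\ell$ by $T\kappa(\ell/T)$. Here $\kappa$ is smooth and convex,
$\kappa(t)=t$ for $t\ge-1$, and $\kappa$ is constant for $t\le-2$.
The resulting metrics are smooth and increase to the original one as $T\to\infty$.
The space of holomorphic sections is finite dimensional. By monotone convergence, the distance from any linear combination of $u_1,u_2$
to this space tends to its distance from $\cF^\bj$.
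By polarization, it suffices to prove the estimate for large $T$, with constants independent of $T$.

Write a $(0,1)$-form as $v=\sum_iv_i$, with $v_i$ proportional to $d\bar x_i$. The Bochner--Kodaira formula for
the Laplacian $\Box=\dbar\dbar^*+\dbar^*\dbar$ reads
\[
(\Box v,v')=(\overline\nabla v,\overline\nabla v')+(\mathcal Rv,v').
\]
Here $\overline\nabla$ preserves the decomposition of $v$, and $\mathcal R$ is the complex Hessian of minus the
logarithm of the density. Since $0\le\kappa'\le1$, the operator $\mathcal R$ is the sum of a diagonal operator,
bounded below by $1/(2\nu)$, and of non-negative forms of rank one
\[
|a_iv_i+a_{i'}v_{i'}|^2,\qquad |a_i|^2,\ |a_{i'}|^2\le\frac{C}{T[x_i,x_{i'}]^2}.
\]
There is one such form for each pair $i<i'$, and it is supported in $[x_i,x_{i'}]\le1$.

Let $f(x)=c\dist(x,\Lambda_2)$, and let $e^f$ act by $v_i\mapsto e^{f(x_i)}v_i$.
Evaluate the Bochner--Kodaira formula on the pair $(e^{-f}u,e^fu)$ and take the real part.
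The first term is at least $-c^2\|u\|^2$. Each rank one form changes by at most
\[
2\bigl(\cosh(f(x_i)-f(x_{i'}))-1\bigr)|a_ia_{i'}|\,|u_i|\,|u_{i'}|\le\frac CT|u_i|\,|u_{i'}| .
\]
Thus, for $c$ small and $T\gg N$, we have
$\operatorname{Re}(\Box e^{-f}u,e^fu)\ge\|u\|^2/(4\nu)$.
The same bound with $f=0$ shows that $\Box$ is invertible.

Take $v=\Box^{-1}\dbar u_2$ and $u=e^fv$. Since $e^f\dbar u_2=\dbar u_2$, we get
$\|e^fv\|\le4\nu\|\dbar u_2\|$. Finally, $(1-\Pi)u_2=\dbar^*v$, so that
\[
(u_1,(1-\Pi)u_2)=(e^{-f}\dbar u_1,e^fv).
\]
This gives the estimate.
\end{proof}

A {\it local observable at $w_a$} is a symmetric Lipschitz function $F$, defined for any number of variables,
with the following properties. It does not change when a variable with $[x_i,w_a]\ge R$ is added, and
$|F|+|\nabla F|\le C^{1+m_a}$.

For a sesquilinear form $G$ and an operator $X$ on $V$, let $GX$ be the form $G(s,Xs')$.
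Define the operator $X_F$ by $\av F_\bj=\av1_\bj X_F$.
We measure forms and operators by the norm $\|\cdot\|_\bj$. By Lemma \ref{lem:num}, $X_F=O(1)$.
For local observables $F$ at $w_a$ and $F'$ at $w_b$, Lemma \ref{lem:num} and Proposition \ref{prop:cl} give
\begin{equation}\label{cl}
\av{F'F}_\bj=\av{F'}_\bj X_F+O\bigl(e^{-c\dist(w_a,w_b)}\bigr).
\end{equation}

\section{The scalar product of quasihole states}\label{sec:4}

\subsection{The main theorem}
By Proposition \ref{prop:OT}, the $P_s$ exhaust the polynomials of degree at most $2D-2$ in each variable which
satisfy \eqref{wheel} and \eqref{hole}. Recall the scalar product \eqref{sp} and the normalization \eqref{Psi}.

\begin{thm}\label{thm:main}
Let $k\ge2$, let $n\ge2$ be even, and let $\nu\ge k(k+1)/2$. There are positive constants $c,C,r_0$, depending only
on $k,\nu,n$, and numbers $Z_N>0$, with the following property.
If the distances between $w_1,\dots,w_n$ are at least $r\ge r_0$, then for all $s,s'\in V(w)$
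\[
\bigl|Z_N^{-1}(\Psi_s,\Psi_{s'})-(s,s')_{KZ}\bigr|\le Ce^{-cr}\|s\|_{KZ}\|s'\|_{KZ}.
\]
For horizontal $s,s'$, the same bound holds for the first derivatives of $Z_N^{-1}(\Psi_s,\Psi_{s'})$ with respect
to the positions $w_a$.
\end{thm}

Before turning to the proof, we record the consequence for adiabatic transport.

\begin{cor}\label{cor:berry}
Consider a braid of total length $L$ along which the distances between the quasiholes are at least $r\ge r_0$.
Up to an error $O(Le^{-cr})$, its Berry holonomy is the monodromy of the functions $\Psi_s$ multiplied by
\[
\exp\Bigl(-\oint\mathcal A\Bigr),\qquad
\mathcal A=\frac\rho2\sum_a\frac{\bar w_a\,dw_a-w_a\,d\bar w_a}{N+|w_a|^2}.
\]
\end{cor}
\begin{proof}
Let $G$ be the matrix $Z_N^{-1}(\Psi_s,\Psi_{s'})$ in a horizontal orthonormal frame.
Apart from its last factor, \eqref{Psi} is holomorphic in $w$. Hence
$Z_N^{-1}(\Psi_s,d\Psi_{s'})$ is the matrix $\partial G+\mathcal AG$.
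In the frame $\Psi_s$, the Berry connection is thus $d+\mathcal A+O(e^{-cr})$.
Since Berry transport is unitary, the errors add up along the path.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The proof occupies the rest of this section. We write $\epsilon$ for an exponentially small error, and we allow the
constant $c$ in its exponent to decrease. Thus a fixed positive power of $\epsilon$ is again $\epsilon$.

Fix a smooth function $0\le\chi\le1$ which is $0$ on $[0,2\delta]$ and $1$ on $[3\delta,\infty)$, and put
$\Xi_b=\prod_i\chi([x_i,w_b])$. By Lemma \ref{lem:num},
\begin{equation}\label{half}
\tfrac12\av1_\bj\le\av{\Xi_b}_\bj\le\av1_\bj .
\end{equation}

Our first task is to express the derivatives of $\av{\Xi_b}_\bj$ through local observables.
Let $j_b=0$ and center at $w_b$. Let $F$ be either $1$ or a real local observable at $w_a$, $a\ne b$.
With $Q_s$ as in \eqref{Q}, define forms
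\[
K_F(y)(s,s')=\int F\,\Xi_b\,\overline{Q_s(y;x)}\,Q_{s'}(y;x)\,d\mu_\bj(x)\qquad(|y_m|<2\delta).
\]
Put $\pi(y)=\prod_my_m\prod_{m<m'}(y_m-y_{m'})$. The factors in \eqref{Q} were chosen so that
\begin{equation}\label{fact}
|P^{\bj''}_s|^2d\mu_{\bj''}=\frac{N_\bj!}{N_{\bj''}!}\,|Q_s|^2\;
\frac{\omega(y)\,d^{2k}y}{|\pi(y)|^{2\alpha}}\;\prod_ie^{2\eta\theta_b(x_i)}\,d\mu_\bj(x).
\end{equation}
Here $\omega$ is smooth and even, with $c\le\omega\le C$ and $|\nabla\omega|\le C$.
For a function $f$ on the polydisc $|y_m|<2\delta$, extended by zero, set
\[
F_f=\sum_{i_1,\dots,i_k}\frac{f\,|\pi|^{2+2\alpha}}\omega(x_{i_1},\dots,x_{i_k})
\prod_{i\ne i_1,\dots,i_k}\chi([x_i,0])\,e^{-2\eta\theta_b(x_i)},
\]
where the sum is over distinct indices. Then \eqref{fact} gives
\begin{equation}\label{KF}
\int f\,|\pi|^2K_F\,d^{2k}y=\av{F_fF}_{\bj''} .
\end{equation}
If $f$ is of class $C^1$ with compact support, then $F_f/\|f\|_{C^1}$ is a local observable at $w_b$.

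\begin{lem}\label{lem:K}
{\rm(i)} Each derivative of $K_F$ is $O(1)$ for $|y_m|\le\delta$, and
$c\|s\|_\bj\le\|s\|_{\bj''}\le C\|s\|_\bj$.

{\rm(ii)} Let $U$ be a function on this polydisc with values in a normed space, each derivative of which is $O(1)$.
Suppose that $\int f|\pi|^2U\,d^{2k}y=O(\epsilon\|f\|_{C^1})$ for all compactly supported $f$.
Then the Taylor coefficients of $U$ at $0$ of degree at most three are $O(\epsilon^c)$.
\end{lem}
\begin{proof}
Apply \eqref{KF} to $|F|$ and $f=|\pi|^{-2}$. By Lemma \ref{lem:num} and Proposition \ref{prop:OT},
\[
\int K_{|F|}(y)(s,s)\,d^{2k}y\le C\|s\|_{\bj''}^2\le C\|s\|_\bj^2 .
\]
Since $Q_s$ is holomorphic in $y$, Cauchy's estimates bound the derivatives of $K_F$.
The coefficient of $\bar y_1y_1$ in $K_1$ is $\av{\Xi_b}_\bj$. So the same estimates and \eqref{half} give
$\|s\|_\bj\le C\|s\|_{\bj''}$.

For (ii), let $f$ be a derivative of order $q$ of a mollifier of width $t$. We find that the derivatives of order $q$ of
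$|\pi|^2U$ at $0$ are $O(t+\epsilon t^{-2k-q-1})$. Take $t$ to be a small power of $\epsilon$.
It remains to note that multiplication by $|\pi|^2$ is injective on the homogeneous polynomials in $y,\bar y$ of each degree.
\end{proof}

From now on we differentiate in a horizontal frame. By Lemma \ref{lem:KZ}, $\av{\Xi_bF}_\bj$ is the coefficient of
$\bar y_1y_1$ in $K_F$, and
\begin{equation}\label{der}
(\partial_{w_b}-\lambda)\av{\Xi_bF}_\bj=\av{\Xi_b'F}_\bj
+c_1[\bar y_1y_1^2]K_F+c_2[\bar y_1y_1y_2]K_F .
\end{equation}
The square brackets denote Taylor coefficients, and
\[
\Xi_b'=e^{\alpha\sum_i\theta_b(x_i)}\,\partial_{w_b}\bigl(\Xi_b\,e^{-\alpha\sum_i\theta_b(x_i)}\bigr).
\]
This is a local observable at $w_b$, since $\Xi_b$ vanishes near the singularity of $\theta_b$. It is odd under
$x\mapsto-x$. The derivative in $\bar w_b$ is the Hermitian conjugate of \eqref{der}.

Next we show that a local observable is almost horizontal when a distant quasihole moves.

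\begin{prop}\label{prop:tr}
Let $j_b=0$, and let $F$ be a real local observable at $w_a$, $a\ne b$. Put $G=\av{\Xi_b}_\bj$, and define $Y$ by
$\av{\Xi_bF}_\bj=GY$. If $w_b$ moves with unit speed, then, with $\epsilon=e^{-c\dist(w_a,w_b)}$ and a real scalar $\lambda'$,
\[
\dot G=\lambda'G+O(1),\qquad Y=X_F+O(\epsilon),\qquad \dot Y=O(\epsilon).
\]
\end{prop}
\begin{proof}
Center at the current position of $w_b$. The first formula follows from \eqref{der} and Lemma \ref{lem:K}(i).
The second follows from \eqref{cl} and \eqref{half}.

Let $X''_F$ be the operator defined by $F$ in the system $\bj''$. By Lemma \ref{lem:K}(i), it is $O(1)$.
Applying \eqref{cl} in that system to \eqref{KF}, we see that $U=K_F-K_1X''_F$ satisfies the hypothesis of
Lemma \ref{lem:K}(ii). So its coefficients of degree at most three are $O(\epsilon)$.
The coefficient of $\bar y_1y_1$ gives $X''_F=Y+O(\epsilon)$.
By \eqref{cl} we also have $\av{\Xi_b'F}_\bj=\av{\Xi'_b}_\bj Y+O(\epsilon)$, and likewise for $\overline{\Xi'_b}$.
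Therefore \eqref{der} and its conjugate give
\[
\frac d{dt}(GY)-\lambda'GY=(\dot G-\lambda'G)Y+O(\epsilon).
\]
This says that $G\dot Y=O(\epsilon)$.
\end{proof}

We use the irreducibility of the monodromy in the following form. Write $\tau(X)=\tr X/\dim V$.

\begin{lem}\label{lem:irr}
Let $M_i$ be the monodromy operators of the standard generators of $B_{n-1}$. Suppose that $V$ carries a norm in which
$\|M_i^{\pm1}\|\le C$. Then $\|X-\tau(X)\|\le C\max_i\|[X,M_i]\|$ for every operator $X$.
\end{lem}
\begin{proof}
By Burnside's theorem there are fixed elements $A_q,A'_q$ of the group algebra of $B_{n-1}$ such that
$\sum_qA_qXA'_q=\tau(X)$ for all $X$. Then $X-\tau(X)=\sum_q[X,A_q]A'_q$.
\end{proof}

The following proposition is the main step. It says that the quasihole states cannot be distinguished locally.

\begin{prop}\label{prop:loc}
Let $w_a=0$ and $j_b=0$ for all $b\ne a$. Suppose that the distances between the points are at least a large constant $r_1$,
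and let $t_a=\min_{b\ne a}\dist(w_a,w_b)$. Then for a local observable $F$ at $w_a$,
\[
X_F=\tau_F+O(e^{-ct_a}).
\]
Here $F\mapsto\tau_F$ is a positive linear functional with $\tau_1=1$. It does not depend on the points $w_b$, $b\ne a$, and it
vanishes on observables which are odd under $x\mapsto-x$.
\end{prop}
\begin{proof}
Let $w^\infty$ be the configuration in which the other $n-1$ points lie on the real great circle, at signed distances
$0,\pm30R,\pm60R,\dots$ from $\infty$. It is invariant under $x\mapsto-x$. We define $\tau_F=\tau(X_F(w^\infty))$.
We may assume that $F$ is real, so that $X_F$ is self-adjoint.

First consider $w^\infty$ itself. Each generator of $B_{n-1}$ is realized by a path of bounded length, along which one point moves at
a time. By Proposition \ref{prop:tr} and \eqref{half}, KZ transport along this path distorts the norm by a bounded amount, up to a
common scalar. The measure $\mu_\bj$ does not depend on the numbering of the moving points, and $|\det M_i|=1$.
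It follows that $\|M_i^{\pm1}\|\le C$. The same proposition gives $M_i^{-1}X_FM_i=X_F+O(e^{-c\sqrt N})$.
By Lemma \ref{lem:irr}, the assertion holds at $w^\infty$.

Given a general configuration, move the points $w_b$, $b\ne a$, one by one to $w^\infty$, starting with the point nearest to
$\infty$. We use geodesics, with detours around the discs of radius $10R$ about the other points.
After travelling a length $t$, the moving point is at distance at least $t_a+t-C$ from $w_a$.
Integrating the estimates of Proposition \ref{prop:tr}, we see that $\tau(X_F)$ and $\tau(X_F^2)$ change by $O(e^{-ct_a})$.
Hence $\tau\bigl((X_F-\tau_F)^2\bigr)=O(e^{-ct_a})$. As $X_F$ is self-adjoint, the assertion follows.
\end{proof}

\medskip
\noindent{\it Proof of Theorem \ref{thm:main}.}\quad
For $\bj=\bz$, put
\[
\av F^{\wedge}=\av F_\bz\prod_{a<b}|w_a-w_b|^{2\gamma}\prod_a\Bigl(1+\frac{|w_a|^2}N\Bigr)^{-\rho}.
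\]
By \eqref{weights} and the definition of $\rho$, the forms $\av1^\wedge$ and $\av{\Xi_b}^\wedge$, written in a horizontal frame, are
invariant under simultaneous rotations of the $w_a$. So is $(\Psi_s,\Psi_{s'})$.

\smallskip
{\it Step 1. The form $\av1^\wedge$ is almost horizontal.}
Assume that the distances are at least $r_1$. Center at $w_b$ and put $\epsilon=e^{-ct_b}$.
Consider \eqref{der} with $F=1$. Since $\Xi'_b$ is odd, Proposition \ref{prop:loc} gives $\av{\Xi_b'}_\bz=O(\epsilon)$.
If $f$ is odd, then so is $F_f$. By \eqref{KF} and Proposition \ref{prop:loc} in the system $\bj''$, Lemma \ref{lem:K}(ii)
applies to $K_1(y)-K_1(-y)$. So the cubic coefficients of $K_1$ are $O(\epsilon)$.
Thus the right hand side of \eqref{der} is $O(\epsilon)$.
The scalar $\lambda=\gamma\sum_{a\ne b}1/w_a$ cancels the logarithmic derivative of the factor in $\av{\,\cdot\,}^\wedge$.
By rotation invariance we conclude that, when $w_b$ moves with unit speed and $s\ne0$ is horizontal,
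\[
\frac d{dt}\log\av{\Xi_b}^\wedge(s,s)=O(e^{-ct_b}).
\]
By Proposition \ref{prop:loc}, $\av{\Xi_b}^\wedge=(\tau_\Xi+O(e^{-ct_b}))\av1^\wedge$, where $\tau_\Xi\ge1/2$ does not depend on the positions.
Therefore, along a path of $w_b$, the change of $\log\av1^\wedge(s,s)$ is at most
\begin{equation}\label{change}
C\max e^{-ct_b}+C\int e^{-ct_b}dt .
\end{equation}

\smallskip
{\it Step 2. Comparison with the KZ form.}
Mark $2n$ equally spaced sites on the equator, and let $w^0$ be a fixed configuration occupying $n$ of them.
Realize the generators of $B_{n-1}$ at $w^0$ by paths of length $O(\sqrt N)$ along which all distances are at least $c\sqrt N$.
By \eqref{change}, the $M_i$ preserve $\av1^\wedge$ up to a relative error $O(e^{-c\sqrt N})$.
Write $(\,,\,)_{KZ}=\av1^\wedge X$, with $X$ positive. As the $M_i$ preserve $(\,,\,)_{KZ}$ exactly, we have
$[X,M_i]=O(e^{-c\sqrt N}\|X\|)$. By Lemma \ref{lem:irr}, there is $Z>0$ such that
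\begin{equation}\label{pinned}
\av1^\wedge(s,s)=Z\,(s,s)_{KZ}\bigl(1+O(e^{-cr})\bigr)
\end{equation}
holds at $w^0$, with $r=\sqrt N$.

Now let $w$ be any configuration with distances at least $r\ge r_0$. The spacing of the sites is at least $r/n$.
So at least $n$ sites are at distance $r/(2n)$ or more from all the $w_a$. Move the points one by one to these sites along
geodesics, with detours around the discs of radius $r/(5n)$ about the other points. Then move them among the sites to $w^0$ in the same way.
Along these paths \eqref{change} is $O(e^{-cr})$. Hence \eqref{pinned} holds at $w$, with the same $Z$.

\smallskip
{\it Step 3. Removal of the auxiliary singularities.}
Put $E_a=\prod_ie^{\alpha\theta_a(x_i)}$. Then $0\le E_a\le1$ and
\[
(\Psi_s,\Psi_{s'})=N!\,\av{E_1\cdots E_n}^\wedge(s,s').
\]
Let $E^T_a$ be obtained from $E_a$ by replacing $\theta_a$ by $\max(\theta_a,-T)$.
Then $|E_a-E_a^T|\le e^{-\alpha T}$, and $e^{-T}E^T_a$ is a local observable at $w_a$.
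By Propositions \ref{prop:cl} and \ref{prop:loc},
\[
\av{E^T_1\cdots E^T_q}_\bz=\tau_{E^T}\av{E^T_1\cdots E^T_{q-1}}_\bz+O(e^{2T-cr})\qquad(1\le q\le n).
\]
Taking $T$ to be a small multiple of $r$, we get
\[
\av{E_1\cdots E_n}_\bz=\tau_E^{\,n}\av1_\bz+O(e^{-cr}).
\]
Here $\tau_E$ is defined by the same trace as before, and $\tau_E\ge c$ by Lemma \ref{lem:num}.
Together with \eqref{pinned}, this proves the first assertion, with $Z_N=N!\,\tau_E^{\,n}Z$.

\smallskip
{\it Step 4. Derivatives.}
By rotation invariance we may differentiate at $w_b=0$. Let $s$ be horizontal with $\|s\|_{KZ}=1$. In the disc $|w_b|<1$, the vector
$Z_N^{-1/2}(1+|w_b|^2/N)^{\rho/2}\Psi_s$ is holomorphic in $w_b$. It is bounded, by the first assertion and because $\rho=O(N)$.
By Cauchy's estimates, $Z_N^{-1}(\Psi_s,\Psi_{s'})$ has bounded second derivatives for $|w_b|<1/2$.
It differs from a constant by $O(e^{-cr})$. Therefore its first derivatives are $O(e^{-cr/2})$.
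\qed

\section{Special cases}\label{sec:5}

\subsection{The case $k=2$}
Here $\dim V=2^{n/2-1}$. The $\Psi_s$ are the Pfaffian quasihole states of \cite{MR,NW}, written as conformal blocks of the Ising
model coupled to a free boson. For $\nu\ge3$, Theorem \ref{thm:main} proves the orthonormality which was derived in \cite{BGN} from
the screening hypothesis. By Corollary \ref{cor:berry}, the quasiholes braid, up to phases, in the spinor representation found in \cite{NW}.

\subsection{The case $k=3$}
The range \eqref{range} begins at $\nu=6$, $\alpha=1/2$, where the particles are semions. The monodromy is the Jones representation
at $q=e^{2\pi i/5}$. For $n\ge4$ its image is dense in the projective unitary group of $V$ \cite{FLW}. So Corollary \ref{cor:berry}
has the following consequence. Any unitary transformation of the quasihole states can be approximated, up to a phase and to any given accuracy,
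by the Berry holonomy of a braid, provided that $N$ is large enough.

\subsection{The range of $\nu$}
We add two remarks about the condition \eqref{range}.

The first concerns the Hamiltonian. The form $\|\dbar u\|^2$, taken with the measure in \eqref{sp}, is the kinetic energy of
anyons in a magnetic field, counted from the lowest Landau level. By Proposition \ref{prop:L2}, its null space on symmetric
functions consists exactly of the elements of $F^{(k)}_N$ of degree at most $2D-2$ in each variable. Thus in the range \eqref{range} no $(k+1)$-body
interaction is needed to impose \eqref{wheel}.

The second concerns $\alpha<2/(k+1)$, which includes bosons and electrons. There \eqref{wheel} no longer follows from square integrability, and
our proofs of Propositions \ref{prop:OT} and \ref{prop:cl} do not apply. Lemma \ref{lem:KZ} holds for every $\nu$.
We expect that, whenever the $(k+1)$-body Hamiltonian of \cite{RR} has a uniform spectral gap, the gap can replace these two propositions.
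We have not proved this.

\end{document}
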